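# The low friction limit of Bismut's hypoelliptic Laplacian: entropy, resonances and failure of the Hodge theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bismut's hypoelliptic Laplacian was designed to connect the Hodge Laplacian ($b\to0$) with the geodesic flow ($b\to\infty$). The first limit is well understood. We prove a spectral form of the second one on every closed oriented manifold with Anosov geodesic flow. The bottom of the spectrum converges to $-h_{\rm top}^2/2$, where $h_{\rm top}$ is the topological entropy. Near the negative axis the eigenvalues obey a Weyl law, to which each positive Pollicott–Ruelle resonance $\mu$ contributes the density $b^2$ on $[-\mu^2/2,0[$. A potential $V/h$ is allowed, provided $hb^2\to\infty$. We also show that the Hodge theorem, proved by Bismut and Lebeau outside a discrete set of values of $b$, fails for infinitely many $b$ on every closed oriented hyperbolic surface.

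## 1. Introduction

### 1.1 Problem and motivations

Let $Q$ be a closed, connected, oriented Riemannian manifold of dimension $d\ge2$, and let $V\in C^\infty(Q;\mathbb R)$. The hypoelliptic Laplacian $B=B_{+,b,V/h}$ of [Bis05] extends the generator of the Langevin process to differential forms on $X=T^*Q$. It depends on $b>0$ and $h\in\,]0,1]$. In suitable units the temperature is $h/2$ and the friction is $\sqrt h/b$.

Bismut introduced $B$ as an interpolation between Hodge theory and the geodesic flow. At the second end the interpolation is a formal limit of rescaled operators [Bis08, §3.8]. We address two questions. What does the spectrum become when $b\to\infty$? Does Hodge theory survive along the whole deformation?

The closest earlier results are the following.

- Bismut and Lebeau [BL] proved the convergence to the Hodge Laplacian as $b\to0$. They also showed that the generalized kernel of $B$ is isomorphic to $H^*(Q)$ for small $b$, and for all $b$ outside a discrete set.
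- Nier, Sang and White [NSW], building on Ren and Tao [RT], treated the joint limit of high friction and low temperature by a Grushin problem. In their regime the low spectrum is real and non-negative, and it is governed by the bar code of $V$. Their article is our starting point. Fixed friction and Morse potentials are studied in [HHS] and [She].
- On symmetric spaces, Bismut [Bis11] carried out the limit $b\to\infty$ for the orbital integrals of a related operator.
- Dyatlov and Zworski [DZ15] obtained Pollicott–Ruelle resonances as viscosity limits. Drouot [Dro] did so for kinetic Brownian motion, a scalar model of $B$ on the unit cosphere bundle.

Drouot's model has neither a speed variable nor forms. Both matter for $B$. The flow expands forms at a rate proportional to the speed, while the harmonic oscillator penalizes large speeds. To our knowledge, no spectral asymptotics were known for $B$ on forms as $b\to\infty$ in variable curvature, and no exceptional value of $b$ was known.

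### 1.2 Main results and comments

Let $M=S^*Q$, let $Z$ be the geodesic vector field on $M$, and let $\varphi_t$ be its flow. Assume that $\varphi_t$ is Anosov, as is the case in negative curvature. Then
$$R(\lambda)=(\lambda-\mathcal L_Z)^{-1}=\int_0^\infty e^{-\lambda t}\varphi_t^*\,dt$$
extends meromorphically to $\mathbb C$ as an operator from smooth forms to currents. Its poles are the Pollicott–Ruelle resonances.

**Definition 1.1.** Let $n_k(\mu)$ be the rank of the residue of $R$ at $\mu$ on $\Omega^k(M)\oplus\Omega^{k-1}(M)$. Set
$$\Sigma(\mu)=\{\tfrac12(\xi^2+r^2)-\mu r:\ \xi\in\mathbb R,\ r>0\},\qquad \Sigma_k=\bigcup_{n_k(\mu)>0}\Sigma(\mu),$$
$$\mathcal U_k=\{\operatorname{Re}z<0\}\setminus\bigcup_{n_k(\mu)>0,\ \mu\notin\mathbb R}\Sigma(\mu).$$

The resonances form a discrete subset of $\{\operatorname{Re}\mu\le h_{\rm top}\}$. Hence the sets $\Sigma(\mu)$ form a locally finite family of relatively closed sets in $\{\operatorname{Re}z<0\}$. In this half-plane, $z\in\Sigma(\mu)$ implies $|\arg(-z)|\ge|\arg\mu|$. So $\mathcal U_k$ is open and contains a sector around the negative axis.

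We write $B^{(k)}$ for $B$ acting on $k$-forms.

**Theorem 1.2.** *Assume that the geodesic flow of $Q$ is Anosov, and let $V\in C^\infty(Q;\mathbb R)$. The following hold as $hb^2\to\infty$ with $h\in\,]0,1]$.*

**a)** *The bottom of the spectrum satisfies*
$$\inf\operatorname{Re}\operatorname{Spec}B\longrightarrow-\tfrac12h_{\rm top}^2 .$$
*The same limit holds for each of $B^{(d-1)}$, $B^{(d)}$ and $B^{(d+1)}$.*

**b)** *Every compact subset of $\{\operatorname{Re}z<0\}\setminus\Sigma_k$ is eventually free of eigenvalues of $B^{(k)}$. For $z$ in this set, after the rescaling of Lemma 2.1, the resolvent converges to*
$$r^{-1}R(\lambda)+r^{-2}R(\lambda)^2\,dr\wedge\mathbf i_Z,\qquad\lambda=\frac r2-\frac zr .$$
*The convergence is weak, as operators from $C_c^\infty$ to currents on $\{p\neq0\}=\,]0,\infty[_r\times M$.*

**c)** *For every $f\in C_c(\mathcal U_k)$, with eigenvalues repeated according to their algebraic multiplicity,*
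$$\frac1{b^2}\sum_{\lambda\in\operatorname{Spec}B^{(k)}}f(\lambda)\longrightarrow\sum_{\mu>0}n_k(\mu)\int_{-\mu^2/2}^0f(x)\,dx .$$

**d)** *Let $V=0$. Let $\mu_*$ be the largest element of $\{0\}\cup\{\mu\in\,]0,h_{\rm top}[\,:n_{d-1}(\mu)>0\}$, and let $-h_{\rm top}^2/2<x_0<-\mu_*^2/2$. For large $b$, the spectrum of $B^{(d-1)}$ in a fixed complex neighbourhood of $[-h_{\rm top}^2/2,x_0]$ consists of simple real eigenvalues*
$$\lambda_j(b)=-\frac{h_{\rm top}^2}2+\frac j{b^2}+O(b^{-3}),\qquad j=0,1,2,\dots,$$
*with a remainder uniform in $j$.*

We say that *the Hodge theorem holds at $b$* if the generalized kernel of $B^{(k)}$ has the dimension of $H^k(Q)$ for every $k$. In particular $B$ must then be injective in degrees larger than the dimension of the base. Below, $J_\nu$ is the Bessel function.

**Theorem 1.3.** *Let $V=0$.*

**a)** *Let $Q$ be a closed oriented surface of curvature $-1$. If*
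$$J_{(1-b^2)/2}(b^2/2)=0,$$
*then $B$ annihilates a non-zero Schwartz $3$-form, so the Hodge theorem fails at $b$. This equation has a solution with $2j+1<b^2<2j+3$ for every integer $j\ge0$.*

**b)** *If the geodesic flow of $Q$ is Anosov, the Hodge theorem on $Q\times S^1$ fails along a sequence $b_j$ with $b_j^2=2j/h_{\rm top}^2+O(j^{-1/2})$.*

**Comments.**

- The condition $hb^2\to\infty$ says that the friction is small compared with the temperature. In this regime the positivity proved in [NSW] is lost: at least $cb^2$ eigenvalues have negative real part. Their limiting distribution in c) does not depend on $V$.
- By c), the spectra for large $b$ determine all positive resonances with their multiplicities. In [DZ15] and [Dro] a resonance attracts finitely many eigenvalues. Here it produces the ladder of the oscillator $\frac12(-b^{-4}\partial_r^2+r^2)-\mu r$ in the speed variable.
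- Statement a) concerns the whole spectrum, including large imaginary parts. It is analogous to the entropy bound for fast dynamos [KY], but here the bound is attained.
- Apart from a), we claim nothing about eigenvalues inside $\Sigma(\mu)$ for non-real $\mu$. We do not study the half-plane $\operatorname{Re}z\ge0$ in Theorem 1.2, nor the limit of determinants.

### 1.3 Outline of the article

Section 2 puts $B$ in semiclassical form and introduces the anisotropic spaces of Faure and Sjöstrand [FS].

Section 3 contains the uniform estimates. They are organized around a strong and a weak norm, as in [KL]. The anisotropic weight is switched off at small and large speeds. This costs nothing in the commutator with the flow, because the flow conserves energy. Hypoellipticity absorbs the commutators with the noise. It also plays this role in [Dro], but a crude estimate is enough for us.

Section 4 solves a Grushin problem whose auxiliary space has dimension of order $b^2$. Section 5 proves the two theorems.

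## 2. Framework

### 2.1 Bismut's hypoelliptic Laplacian

We follow the conventions of [NSW, §2] and sum over repeated indices. An orthonormal frame of $TQ$ gives horizontal and vertical frames $f_i,\hat f^i$ of $TX$, with dual frames $f^i,\hat f_i$. Let $\nabla$ be the connection induced by the Levi-Civita connection, $\Delta^V$ the vertical Laplacian, $N^V$ the vertical degree, and $\mathcal Y$ the geodesic vector field on $X$. Put $\mathcal K_{ij}=\langle R^{TQ}(f_i,p)p,f_j\rangle$. Then $B=b^{-2}\alpha+b^{-1}\beta+\gamma$, where
$$
\begin{aligned}
\alpha&=\tfrac12(-\Delta^V+|p|^2-d)+N^V,\qquad \beta=-\nabla_{\mathcal Y}+h^{-1}(f_iV)\nabla_{\hat f^i},\\
\gamma&=(\mathcal K+h^{-1}\operatorname{Hess}V)_{ij}(f^i-\hat f_i)\mathbf i_{f_j+\hat f^j}\\
&\qquad-\tfrac14\langle R^{TQ}(f_i,f_j)f_k,f_l\rangle(f^i-\hat f_i)(f^j-\hat f_j)\mathbf i_{f_k+\hat f^k}\mathbf i_{f_l+\hat f^l}.
\end{aligned}\tag{2.1}
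$$

Let $\mathcal S$ be the space of Schwartz forms. We use the following qualitative facts for fixed parameters ([BL, Chapters 3 and 15], [Leb]).

- The closure of $B|_{\mathcal S}$ in $L^2$ has compact resolvent, and its eigenvalues depend continuously on $b$.
- If $u\in L^2$ and $(B-z)u\in\mathcal S$, then $u\in\mathcal S$.
- $B$ is the anticommutator of two operators of degrees $+1$ and $-1$, each of square zero.

The compactness and regularity statements also hold for scalar geometric Kramers–Fokker–Planck operators with an additional $C_c^\infty$ potential, and for their adjoints.

### 2.2 Scalings

Set
$$\varepsilon=b^{-2},\qquad\tau=(hb^2)^{-1},\qquad\text{so that }0<\varepsilon\le\tau\to0 .$$
Let $Y$ be the Hamiltonian vector field of $\frac12|p|^2+\tau V$. The Jacobi equation reads
$$\mathcal L_Y=\nabla_Y+\hat f_i\mathbf i_{f_i}-(\mathcal K+\tau\operatorname{Hess}V)_{ij}f^i\mathbf i_{\hat f^j}.\tag{2.2}$$

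**Lemma 2.1.** *By a real automorphism of $L^2$ and of $\mathcal S$ which preserves the degree, $B$ is conjugate to*
$$P=\tfrac12(-\varepsilon^2\Delta^V+|p|^2)-\mathcal L_Y+\varepsilon(N^V-\tfrac d2)+\varepsilon^2\mathcal R,\tag{2.3}$$
*where $\mathcal R=-\frac14\langle R^{TQ}(f_i,f_j)f_k,f_l\rangle f^if^j\mathbf i_{\hat f^k}\mathbf i_{\hat f^l}$.*

*Proof.* Replace $p$ by $bp$ in the coefficients of the forms. Then conjugate by the algebra automorphism $\Theta$ defined by $\Theta f^i=f^i-\hat f_i$ and $\Theta\hat f_i=\varepsilon\hat f_i$. It is parallel, and
$$\Theta^{-1}(f^i-\hat f_i)\Theta=f^i,\qquad\Theta^{-1}\mathbf i_{f_j+\hat f^j}\Theta=\varepsilon\,\mathbf i_{\hat f^j},\qquad\Theta^{-1}N^V\Theta=N^V-\varepsilon^{-1}\hat f_i\mathbf i_{f_i}.$$
Insert these identities in (2.1) and use (2.2). ∎

This is a rescaled version of a formula of [Bis05].

Adding a constant to $V$, we may assume $V\ge0$. Put $r=(|p|^2+2\tau V)^{1/2}$, so that $Yr=0$. Let $I\subset\,]0,\infty[$ be a compact interval. For small $\tau$, the map $(q,p)\mapsto(r,(q,p/|p|))$ identifies $\{r\in I\}$ with $I\times M$. A $k$-form $u_1+dr\wedge u_2$ becomes a function of $r$ with values in the sections of
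$$E=\Lambda^kT^*M\oplus\Lambda^{k-1}T^*M .$$
On $E$ put $\mathbf Z=\mathcal L_Z$ and $\mathbf n(u_1,u_2)=(0,\mathbf i_Zu_1)$. These operators commute, and $\mathbf n^2=0$.

We write $\mathcal D^j$ for any differential operator of order at most $j$ on $M$ whose coefficients are bounded in $C^\infty(I\times M)$. The field $Y$ is tangent to $M$ and equals $rZ+O(\tau)$. Also $\partial_{|p|}=(|p|/r)\partial_r$. Therefore
$$\mathcal L_Y=r\mathbf Z+\mathbf n+\tau\mathcal D^1,\qquad\Delta^V=\Big(1-\frac{2\tau V}{r^2}\Big)\partial_r^2+\mathcal D^0\partial_r+\sum_{j\ge1}S_j^2+\mathcal D^0.\tag{2.4}$$
Here the $S_j$ are finitely many covariant derivatives along fibrewise infinitesimal rotations, divided by $|p|$. They are vertical and tangent to $M$. We set $D_0=\varepsilon\partial_r$ and $D_j=\varepsilon S_j$. The model operator is
$$P_0=\tfrac12(-D_0^2+r^2)-r\mathbf Z-\mathbf n .$$

### 2.3 Functional spaces on $M$

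Write $\tilde Z$ for the lift of $Z$ to $T^*M$, and $\tilde\varphi_t$ for the lifted flow. Let $T^*M=E_+^*\oplus E_0^*\oplus E_-^*$ be the splitting into expanded, neutral and contracted covectors. The next lemma is a variant of the constructions in [FS] and [Bon].

**Lemma 2.2.** *There are smooth functions $m$ and $|\eta|>0$ on $T^*M\setminus0$, homogeneous of degrees $0$ and $1$, and a constant $c>0$, with the following properties. We have $m=\pm1$ near $E^*_\pm$ and $\tilde Zm\ge0$. Moreover, uniformly for vector fields $Z'$ which are $C^1$-close to $Z$,*
$$\tilde Z'(m\log|\eta|)+\eta(Z)^2/|\eta|^2\ge c\qquad\text{for large }|\eta|.$$

*Proof.* Averaging the logarithm of a norm along the flow gives $|\eta|$ with $\pm\tilde Z\log|\eta|>0$ on $E^*_\pm$.

On the sphere bundle consider the attractor–repeller pairs $(E_+^*,E_0^*\oplus E_-^*)$ and $(E_+^*\oplus E_0^*,E_-^*)$. For each pair take a smooth $\kappa$ with values in $[0,1]$, equal to $1$ near the attractor and to $0$ near the repeller. Put $\kappa_T=\frac1{2T}\int_{-T}^T\kappa\circ\tilde\varphi_t\,dt$.

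By hyperbolicity there is $T_0$ such that, on every orbit outside the pair, $\kappa$ vanishes before some time $t_0$ and equals $1$ after $t_0+T_0$. For $T>2T_0$ it follows that $\tilde Z\kappa_T=1/(2T)$ wherever $\frac14\le\kappa_T\le\frac34$. Also $\kappa_T\to\frac12$ locally uniformly outside the pair. For large $T$, the sets $\{\kappa_T\ge\frac34\}$ and $\{\kappa_T\le\frac14\}$ lie in arbitrarily small neighbourhoods of the attractor and the repeller respectively.

Compose $\kappa_T$ with a smooth function which is $0$ on $[0,\frac14]$, is $1$ on $[\frac34,1]$, and has positive derivative in between. The two pairs give functions $m_1,m_2$, and $\tilde Z'm_i\ge0$ for $Z'$ close to $Z$. Set $m=m_1+m_2-1$.

At a point where $\tilde Zm=0$, there are three cases: $m=1$ and the point is near $E_+^*$; $m=-1$ and it is near $E_-^*$; or $m=0$ and it is near $E_0^*$. In each case $m\tilde Z\log|\eta|+\eta(Z)^2/|\eta|^2>0$. This persists in a neighbourhood of $\{\tilde Zm=0\}$ and for $Z'$ close to $Z$. Outside that neighbourhood, $(\tilde Z'm)\log|\eta|$ tends uniformly to $+\infty$. ∎

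Fix a metric on $E$ and the Liouville measure $dx$ on $M$. Let $\Lambda=(1+\nabla^*\nabla)^{1/2}$ on $M$. The metric, $\Lambda$ and the quantization are taken diagonal in the two summands of $E$. We write $\Psi^s$ for a uniformly bounded family of pseudodifferential operators of order $s$ on $M$, and $\Psi^{s+}$ when this holds for every order larger than $s$.

Given a large $L$, let $G$ be smooth and equal to $Lm\log|\eta|$ for large $\eta$. Put
$$A_\rho=\operatorname{Op}(e^{\rho G}),\qquad 0\le\rho\le1,\qquad A_0=\mathrm{Id}.$$
After replacing $G(x,\eta)$ by $G(x,\hbar\eta)$ for a small fixed $\hbar$, all the $A_\rho$ are invertible, with pseudodifferential inverses. The symbolic calculus gives
$$A_\rho\mathcal D^jA_\rho^{-1}-\mathcal D^j\in\Psi^{(j-1)+},\qquad(\partial_\rho A_\rho)A_\rho^{-1}\in\Psi^{0+}.\tag{2.5}$$
If $\mathbf Z'$ is a first order operator with scalar principal part $Z'$, then
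$$A_\rho\mathbf Z'A_\rho^{-1}=\mathbf Z'-\rho\operatorname{Op}(\tilde Z'G)+\Psi^{-1+}.\tag{2.6}$$

Set $\mathcal H^s=A_1^{-1}H^s(M;E)$. We use three known results.

**(R1)** ([FS], [DZ16, §3], [Bon, §1].) For large $L$ and $s\in\{0,-2\}$, the operator $\mathbf Z$ with its maximal domain generates a strongly continuous semigroup on $\mathcal H^s$. Its resolvent is $R(\lambda)$, and it is meromorphic in $\operatorname{Re}\lambda>-1$. The Riesz projectors $\Pi_\mu$ have finite rank and do not depend on the space. The same holds for $Z+\psi$ on functions, for $\psi\in C^\infty(M)$.

**(R2)** ([GLP], [Hum].) On $(d-1)$-forms in $\ker\mathbf i_Z$, the number $h_{\rm top}$ is an algebraically simple resonance, and no resonance has larger real part. On forms of any other degree in $\ker\mathbf i_Z$, all resonances have real part less than $h_{\rm top}$.

The orientability hypothesis of (R2) holds because the stable and unstable bundles project isomorphically onto $p^\perp\subset TQ$. Splitting off the contact form, we get $n_k(h_{\rm top})=1,2,1$ for $k=d-1,d,d+1$, and $0$ otherwise.

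**(R3)** Write the unstable Jacobian of $\varphi_t$ as $J^u_t=\exp\int_0^t\psi^u\circ\varphi_s\,ds$, with $\psi^u$ continuous. By the volume lemma of [BR], $t^{-1}\log\int_MJ_t^u\,dx\to h_{\rm top}$.

### 2.4 Metrics on $\Lambda^kT^*X$

Let $\mathbf Y$ be a first order operator with scalar principal part $Y$. We say that $\mathbf Y$ has *rate at most $\Phi$* for a hermitian metric if
$$2\operatorname{Re}(\mathbf Yu,u)\le Y|u|^2+2\Phi|u|^2$$
pointwise. Since $Yr=0$, this property is preserved by convex combinations of metrics with coefficients depending on $r$.

**Lemma 2.3.** *Let $\delta>0$. Assume that $\mathbf Z$ has rate at most $\psi\in C^\infty(M)$ on $E$, and that $|\mathbf n|\le\delta$. For $a$ small, and then $\tau$ small, there is a metric on $\Lambda^kT^*X$ with the following properties. It depends smoothly on $\tau$ and is parallel outside a compact set. On $\{a\le r\le1/a\}$ it satisfies $|u|^2dq\,dp=|u|_E^2\,dr\,dx$. The rate of $\mathcal L_Y$ is at most*
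$$2\delta\ \text{ for }r\le a,\qquad r\psi+2\delta\ \text{ for }a\le r\le1/a,\qquad|p|^2/4\ \text{ for }r\ge1/a .$$

*Proof.* Make the frames $f^i,\hat f_i$ orthogonal, with $|f^i|=1$ and $|\hat f_i|=\sigma$. By (2.2) the rate is at most $C(\sigma+(|p|^2+\tau)/\sigma)$. A small $\sigma$ gives the required bound for $r\le a$, and a large $\sigma$ gives it for $r\ge1/a$.

On $\{a/2\le r\le2/a\}$, the density $dq\,dp/(dr\,dx)$ is a function of $r$ up to $O(\tau)$. By (2.4), the metric defined there by $|u|^2dq\,dp=|u|_E^2\,dr\,dx$ has rate at most $r\psi+\delta+O(\tau)$. Glue the three metrics on $[a/2,a]$ and on $[1/a,2/a]$ by a partition of unity in $r$. ∎

## 3. Lower bounds in anisotropic norms

### 3.1 Choice of the norms

Fix $\delta>0$ and a compact set $K\subset\{\operatorname{Re}z\le-4\delta\}$. We treat two operators at once, and in this section $P$ denotes either of them.

The first is (2.3) on $k$-forms, for which we put $\mathbf Y=\mathcal L_Y$. The second is a scalar operator attached to a real $\psi\in C^\infty(M)$:
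$$P_\psi=\tfrac12(-\varepsilon^2\Delta^V+|p|^2)-\mathbf Y,\qquad\mathbf Y=Y+\Phi,\qquad\Phi=\zeta_1(r)\,r\psi+\zeta_2(r)\,|p|^2/4.\tag{3.1}$$
Here $0\le\zeta_1\le1$ is smooth, supported in $[a/2,2/a]$ and equal to $1$ on $[a,1/a]$, and $\zeta_2=(1-\zeta_1)1_{r\ge1}$. For $P_\psi$ we take $E=\mathbb C$, $\mathbf Z=Z+\psi$ and $\mathbf n=0$.

We make the following choices, in this order.

1. Take $C_0\ge1$ with $\operatorname{Re}\langle\mathbf Zv,v\rangle\le(C_0-1)\|v\|^2$ on $M$. Take $L$ such that $Lc\ge C_0$ and (R1) holds.

2. Apply the sharp Gårding inequality to the symbol in Lemma 2.2, which has order $0+$. With (2.6), it gives
$$\operatorname{Re}\langle A_\rho\mathbf Z'A_\rho^{-1}v,v\rangle\le(1-\rho)C_0\|v\|^2+C_1\big(\|\Lambda^{-1}\mathbf Zv\|^2+\|\Lambda^{-1/4}v\|^2\big)\le C_2\|v\|^2.\tag{3.2}$$
This holds for $\rho\in[0,1]$ and for all $\mathbf Z'$ as in (2.6) in a $C^\infty$-neighbourhood of $\mathbf Z$. We may assume $C_2\ge h_{\rm top}$.

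3. Multiply the metric on the second summand of $E$ by a small constant, so that $\|A_\rho\mathbf nA_\rho^{-1}\|\le\delta$ for all $\rho$. Since $\mathbf Z$, $A_\rho$ and $\Lambda$ are diagonal, (3.2) remains valid in a possibly smaller neighbourhood of $\mathbf Z$.

4. Put $I=[a,1/a]$ and $I'=[3a,1/(3a)]$. Take $a$ so small that Lemma 2.3 applies and
$$C_2r\le\delta/2+r^2/8\qquad\text{for }r\notin I'.\tag{3.3}$$

From now on $\tau$ is small, and constants may depend on all these choices.

We give $\Lambda^kT^*X$ the metric of Lemma 2.3. In the scalar case we only multiply the metric by the corresponding density factor, cut off in $r$. In both cases, for small $a$, the rate of $\mathbf Y$ on $\{r\notin I\}$ is at most $2\delta+|p|^2/4$.

Choose cut-offs $\chi,\rho,\chi_1\in C_c^\infty(\,]a,1/a[\,;[0,1])$ with $\chi=1$ on $I'$, $\rho=1$ near $\operatorname{supp}\chi$, and $\chi_1=1$ near $\operatorname{supp}\rho$. Let $A$ act as $A_{\rho(r)}$ on $\{r\}\times M$ for $r\in I$, and as the identity elsewhere. The strong and weak norms are
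$$\mathcal N(u)=\|Au\|+\|\varepsilon\nabla^VAu\|,\qquad\|y\|_-=\|y\|_{L^2(\mathbb R_r;\mathcal H^{-2})} .$$

### 3.2 Control by the weak norm

**Proposition 3.1.** *Let $z\in K$, $u\in\mathcal S$ and $g=A(P-z)u$. For small $\tau$,*
$$\mathcal N(u)\le C\big(\|g\|+\|\chi u\|_-\big),\tag{3.4}$$
$$\|(P_0-z)\chi u-\chi(P-z)u\|_-\le C\tau\big(\mathcal N(u)+\|g\|\big).\tag{3.5}$$

*Proof.* Write $v=Au$, $w=\chi v$ and $\mathcal N=\mathcal N(u)$. By (2.4) and (2.5),
$$g=\Big(\tfrac12(-\varepsilon^2\Delta^V+|p|^2)-A\mathbf YA^{-1}-z+W\Big)v,\tag{3.6}$$
where
$$W=\tau D_0\Psi^0D_0+\varepsilon\sum_{j\ge0}D_j\Psi^{0+}+\varepsilon^2\Psi^{0+}+O_{L^2\to L^2}(\tau).$$
Moreover $A\mathbf YA^{-1}=\mathbf Y+\Psi^{0+}$. The pseudodifferential factors are smooth in $r$ and supported in $\operatorname{supp}\rho$. On $I\times M$ the norms of $D_jv$ and $D_j^*v$ are $O(\mathcal N)$.

*Step 1: the remainder $W$.* Let $\|\cdot\|_1=\|\cdot\|+\|\nabla^V\cdot\|$, and let $\|\cdot\|_1'$ be the dual norm. The vertical fields and their brackets with $\mathcal Y$ span $TX$. Hörmander's estimate [Hö67, (3.4)], applied componentwise, gives some $s>0$ such that
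$$\|\Lambda^s\chi_1v\|\le C\|\chi_1v\|_{H^s(X)}\le C\big(\|\chi_1v\|_1+\|\nabla_{\mathcal Y}\chi_1v\|_1'\big).$$
This estimate involves no small parameter.

The operator $\mathbf Y-\nabla_{\mathcal Y}$ contains only vertical derivatives. We can therefore use (3.6) to bound the right-hand side by
$$C\big(\varepsilon^{-1}\mathcal N+\|g\|+\|\Lambda^{s/2}\chi_1v\|\big).$$
Since $\|\Lambda^{s/2}\chi_1v\|^2\le\|v\|\,\|\Lambda^s\chi_1v\|$, we obtain
$$\|\Lambda^{s/2}\chi_1v\|\le C\varepsilon^{-1/2}(\mathcal N+\|g\|).$$
This controls every term $\Psi^{0+}v$. As $\varepsilon\le\tau$, it follows that for all $v'\in\mathcal S$,
$$|\langle Wv,v'\rangle|\le C\tau^{1/2}(\mathcal N+\|g\|)\big(\|v'\|+\|\varepsilon\nabla^Vv'\|\big).\tag{3.7}$$

*Step 2: integration by parts.* We bound $\operatorname{Re}\langle A\mathbf YA^{-1}v,v\rangle$ on three $Y$-invariant regions.

- On $\{r\notin I\}$ we have $A=\mathrm{Id}$. The rate bound gives at most $\int(2\delta+|p|^2/4)|v|^2$.
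- On $\{r\in I\setminus I'\}$ write $\mathbf Y=r\mathbf Z'+\mathbf n$, with $\mathbf Z'=\mathbf Z+\tau\mathcal D^1$. Then (3.2) and (3.3) give the same bound.
- On $\{r\in I'\}$ we have $\rho=1$ and $v=w$. We use the first inequality of (3.2).

Also $\operatorname{Re}\langle-\varepsilon^2\Delta^Vv,v\rangle=\|\varepsilon\nabla^Vv\|^2+O(\varepsilon)\mathcal N^2$. Pairing (3.6) with $v$ and using $\operatorname{Re}z\le-4\delta$, we get
$$\tfrac12\|\varepsilon\nabla^Vv\|^2+2\delta\|v\|^2\le\|g\|\|v\|+C\big(\|\Lambda^{-1}\mathbf Zw\|^2+\|\Lambda^{-1/4}w\|^2\big)+C\tau^{1/2}(\mathcal N+\|g\|)^2.\tag{3.8}$$

*Step 3: the flow direction.* Let $\Gamma=\frac12\Lambda^{-1}(\mathbf Z-\mathbf Z^*)\Lambda^{-1}$. It is skew-adjoint, of order $-1$, and independent of $r$. Hence
$$\operatorname{Re}\langle D_0^2w,\Gamma w\rangle=0,\qquad\operatorname{Re}\langle r\mathbf Zw,\Gamma w\rangle\ge a\|\Lambda^{-1}\mathbf Zw\|^2-C\|\Lambda^{-1/2}w\|^2.$$
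By (2.4) and (3.6),
$$\chi g=-\tfrac12D_0^2w-r\mathbf Zw+\Psi^{0+}w+\Big[\tau\Psi^1w+\tau D_0\Psi^0D_0w-\tfrac12\sum_{j\ge1}D_j^2w+\chi Wv+O_{L^2}(\varepsilon\mathcal N)\Big].$$
Pair this identity with $\Gamma w$. The term $\Psi^{0+}w$ contributes $O(\|\Lambda^{-1/4}w\|^2)$. The bracket contributes $O(\tau^{1/2})(\mathcal N+\|g\|)^2$, by (3.7) and because $\|D_j^*\Gamma\|=O(\varepsilon)$ for $j\ge1$. Thus
$$\|\Lambda^{-1}\mathbf Zw\|^2\le C\big(\|g\|^2+\|\Lambda^{-1/4}w\|^2+\tau^{1/2}\mathcal N^2\big).$$
Together with (3.8) this gives $\mathcal N\le C(\|g\|+\|\Lambda^{-1/4}w\|)$. Interpolating the last norm between $\|w\|$ and $\|\Lambda^{-2}w\|=\|\chi u\|_-$ proves (3.4).

*Step 4: comparison with the model.* By (2.4),
$$\chi P-P_0\chi=\tau r^{-2}VD_0^2\chi+\varepsilon\mathcal D^0D_0+\tau\mathcal D^2,$$
with coefficients supported in $\operatorname{supp}\chi$, where $A=A_1$. By (2.5), $\mathcal D^2$ maps $\mathcal H^0$ to $\mathcal H^{-2}$. So the left-hand side of (3.5) is at most $C\tau(\mathcal N+\|D_0^2\chi u\|_-)$. The definition of $P_0$ then gives
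$$\|D_0^2\chi u\|_-\le2\|(P_0-z)\chi u\|_-+C\mathcal N\le C(\mathcal N+\|g\|)+C\tau\|D_0^2\chi u\|_- .$$
Absorbing the last term proves (3.5). ∎

### 3.3 The non-resonant component

Let $\Pi$ be the sum of the projectors $\Pi_\mu$ over the finitely many resonances of $\mathbf Z$ with $\Sigma(\mu)\cap K\neq\emptyset$. It commutes with $P_0$.

**Proposition 3.2.** *With the notation of Proposition 3.1,*
$$\|(1-\Pi)\chi u\|_-\le C\|(1-\Pi)\chi(P-z)u\|_-+C\tau^{1/2}\big(\mathcal N(u)+\|g\|\big).\tag{3.9}$$
*In particular, if $\Pi=0$ and $\tau$ is small, then $\mathcal N(u)\le C\|g\|$ and $P$ has no eigenvalue in $K$.*

*Proof.* The symbol of $P_0-z$ in the variable $r$ is
$$\mathbf p(r,\xi)=r(\lambda-\mathbf Z)-\mathbf n,\qquad\lambda=r^{-1}\big(\tfrac12(\xi^2+r^2)-z\big).$$
For $r\in I$, $\xi\in\mathbb R$ and $z\in K$, the values of $\lambda$ form a closed subset of $\{\operatorname{Re}\lambda>0\}$ with bounded imaginary part. By the choice of $\Pi$, the function $R(\lambda)(1-\Pi)$ has no pole on this set. By (R1) it is uniformly bounded there on $\mathcal H^{-2}$. So $\mathbf p$ has the uniformly bounded inverse $r^{-1}R(\lambda)+r^{-2}R(\lambda)^2\mathbf n$ on $\ker\Pi$.

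For $\phi\in C_c^\infty(\mathbb R)$ define the windowed Fourier transform
$$\mathcal T_\phi y(r,\xi)=(2\pi)^{-1/2}\varepsilon^{-3/4}\int e^{-i\xi r'/\varepsilon}\phi\Big(\frac{r'-r}{\sqrt\varepsilon}\Big)y(r')\,dr'.$$
It multiplies $L^2$ norms by $\|\phi\|_{L^2}$, and
$$\mathcal T_\phi(ry)=r\mathcal T_\phi y+\sqrt\varepsilon\,\mathcal T_{t\phi(t)}y,\qquad\mathcal T_\phi(D_0y)=i\xi\mathcal T_\phi y-\sqrt\varepsilon\,\mathcal T_{\phi'}y .$$
The second identity gives
$$\mathcal T_\phi D_0^2y=-\xi^2\mathcal T_\phi y-2\sqrt\varepsilon\,\mathcal T_{\phi'}D_0y-\varepsilon\mathcal T_{\phi''}y.$$

Take $\|\phi\|_{L^2}=1$ and $y=(1-\Pi)\chi u$. Then $\mathcal T_\phi y$ is supported in $\{r\in I\}$, takes values in $\ker\Pi$, and satisfies
$$\mathbf p\,\mathcal T_\phi y=\mathcal T_\phi(P_0-z)y+O(\varepsilon^{1/2}\mathcal N(u))\quad\text{in }L^2(dr\,d\xi;\mathcal H^{-2}).$$
Inverting $\mathbf p$ and using (3.5) gives (3.9). The last assertion follows from (3.4). ∎

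## 4. The Grushin problem

Now $P$ acts on $k$-forms and $K\subset\mathcal U_k$. All resonances occurring in $\Pi$ are then real and positive.

Choose a basis $e_1,\dots,e_\nu$ of $\operatorname{Ran}\Pi$ in which the commuting operators $\mathbf Z$ and $\mathbf n$ are upper triangular. Their diagonal entries are resonances $\mu_i$ and zeros respectively. Write $\Pi=\sum e_i\ell_i$ and $\ell=(\ell_1,\dots,\ell_\nu)$. By (R1), $e_i\in\mathcal H^0$ and $\ell_i$ is continuous on $\mathcal H^{-2}$.

On $L^2(\mathbb R;\mathbb C^\nu)$ consider
$$H=\operatorname{diag}(H_i),\qquad H_i=\tfrac12(-D_0^2+r^2)-\mu_ir,\qquad\operatorname{Spec}H_i=-\tfrac12\mu_i^2+\varepsilon(\mathbb N+\tfrac12).$$
Let $F=\bigoplus F_i$ be the spectral subspace of $H$ for $]-\infty,-2\delta]$, and let $\pi_F$ be the orthogonal projection onto it. Then $\dim F=O(1/\varepsilon)$, and $H$ and $D_0$ are uniformly bounded on $F$.

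By (3.3), the potential of $H_i$ is at least $-\delta/2$ outside $I'$. The Agmon estimate for Hermite functions therefore gives
$$\|f\|_{L^2(\mathbb R\setminus I')}\le Ce^{-c/\varepsilon}\|f\|,\qquad f\in F.\tag{4.1}$$

Choose smooth sections $e_i^\varepsilon$ within $\varepsilon^2$ of $e_i$ in $\mathcal H^0$. Choose pairings $\ell_i^\varepsilon$ with smooth sections within $\varepsilon^2$ of $\ell_i$ in $(\mathcal H^0)^*$. Define
$$R_-f=\chi\sum_if_ie_i^\varepsilon,\qquad R_+u=\pi_F\ell^\varepsilon(\chi u),$$
$$\mathcal P(z)=\begin{pmatrix}P-z&R_-\\R_+&0\end{pmatrix}:D(P)\oplus F\to L^2\oplus F .$$

**Proposition 4.1.** *For small $\tau$ and $z\in K$, the operator $\mathcal P(z)$ is invertible. The lower right entry of its inverse is*
$$E_{-+}(z)=z-H|_F+S(z)+O(\tau),\tag{4.2}$$
*where $S(z)$ is uniformly bounded and strictly upper triangular in the decomposition $\bigoplus F_i$.*

*Proof.* Suppose that
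$$(P-z)u+R_-u_-=0,\qquad R_+u=f_+.\tag{4.3}$$
Then $u\in\mathcal S$. Put $\mathcal M=\mathcal N(u)+\|u_-\|$. In the notation of Proposition 3.1, $\|g\|\le C\|u_-\|$. By (4.1),
$$\chi R_-u_-=\sum_i u_{-,i}e_i+O(\varepsilon^2\mathcal M).$$
So (3.9) gives
$$\|(1-\Pi)\chi u\|_-\le C\tau^{1/2}\mathcal M.\tag{4.4}$$

Set $y=\ell(\chi u)$. Applying $\ell$ to (3.5), we obtain in $L^2$
$$(H-S_0-z)y+u_-=O(\tau\mathcal M),\qquad\pi_Fy=f_++O(\varepsilon^2\mathcal M).$$
Here $S_0$ is $1_I(r)$ times the strictly upper triangular part of the matrix of $r\mathbf Z+\mathbf n$.

On $F^\perp$ we have $\|(H-z)^{-1}\|\le1/(2\delta)$. The compression $T_z$ of $H-S_0-z$ to $F^\perp$ is triangular, so it has a uniformly bounded triangular inverse. Projecting the equation onto $F^\perp$ and then onto $F$ gives
$$y=\big(1+T_z^{-1}(1-\pi_F)S_0\big)f_++O(\tau\mathcal M),\qquad u_-=(z-H)f_++\pi_FS_0y+O(\tau\mathcal M).\tag{4.5}$$
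Combining (3.4), (4.4) and (4.5), we find $\mathcal M\le C\|f_+\|+C\tau^{1/2}\mathcal M$. Hence
$$\mathcal M\le C\|f_+\|.\tag{4.6}$$

Thus $\mathcal P(z)$ is injective. It is Fredholm of index zero, hence invertible. Finally $u_-=E_{-+}f_+$, so (4.5) gives (4.2) with $S(z)=\pi_FS_0(1+T_z^{-1}(1-\pi_F)S_0)$. ∎

By the general theory of Grushin problems [SZ], the eigenvalues of $P$ in the interior of $K$ are the zeros of the holomorphic function $\det E_{-+}$, with the same multiplicities.

## 5. Spectral consequences

### 5.1 The limiting resolvent and the Weyl law

*Proof of Theorem 1.2 b).* If $K$ does not meet $\Sigma_k$, then $\Pi=0$, and Proposition 3.2 excludes eigenvalues in $K$.

Let $f\in C_c^\infty(\{p\ne0\})$ and $u=(P-z)^{-1}f$. Take $a$ so small that the supports of $f$ and of a given test form lie over the interior of $I'$. By Proposition 3.2, $\chi u$ is bounded in $L^2(\mathbb R;\mathcal H^0)$. The coordinates $(r,x)$ converge smoothly to polar coordinates as $\tau\to0$. By (3.5), every weak limit $y$ of $\chi u$ satisfies
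$$(r^2/2-z-r\mathbf Z-\mathbf n)y=f.$$
Since $r/2-z/r$ is never a resonance, this determines $y$ and gives the stated formula. ∎

*Proof of Theorem 1.2 c).* By a partition of unity, it suffices to work in an open disc $U$ with $K=\overline U\subset\mathcal U_k$. If $\Pi=0$, both sides vanish. Otherwise consider
$$\phi_\tau=\varepsilon\log|\det E_{-+}|.$$
These functions are subharmonic in $U$. They are uniformly bounded above, because $\dim F=O(1/\varepsilon)$ and $E_{-+}$ is bounded.

Let $\operatorname{Im}z\ne0$. The block triangular matrix $z-H|_F+S(z)$ has determinant $\det(z-H|_F)$, and its inverse has norm $O(|\operatorname{Im}z|^{-\nu})$. By (4.2),
$$\phi_\tau(z)=\varepsilon\log|\det(z-H|_F)|+O_z(\tau)\longrightarrow\phi(z):=\sum_{i=1}^\nu\int_{-\mu_i^2/2}^{-2\delta}\log|z-x|\,dx .$$
The compactness theorem for subharmonic functions [Hö83, Theorem 4.1.9] upgrades this to convergence in $L^1_{\rm loc}(U)$.

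Therefore $\frac1{2\pi}\Delta\phi_\tau\to\frac1{2\pi}\Delta\phi$ weakly as positive measures. The left-hand side is $\varepsilon$ times the counting measure of the eigenvalues. The right-hand side is $\sum_i1_{[-\mu_i^2/2,0[}\,dx$ in $U$. The positive resonances not occurring in $\Pi$ contribute nothing in $U$. ∎

### 5.2 The bottom of the spectrum

*Proof of Theorem 1.2 a).* By c) and (R2), eigenvalues accumulate at $-h_{\rm top}^2/2$ in degrees $d-1$, $d$ and $d+1$. It remains to prove a lower bound in every degree $k$, uniformly in $\operatorname{Im}z$. We do this by comparison with the scalar operator (3.1).

*Step 1: an adapted metric.* Fix a small $\delta>0$ and a smooth $\psi$ with $\psi^u<\psi<\psi^u+\delta$. On the whole exterior algebra, $d\varphi_t$ has norm at most $CJ_t^u$ for $t\geq0$. For $\omega\in\Lambda T_x^*M$ put
$$|\omega|_*^2=\int_0^T\exp\Big(-2\int_{-t}^0\psi(\varphi_sx)\,ds\Big)|\varphi_t^*\omega|^2\,dt .$$
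For large $T$, the integrand at $t=T$ is at most its value at $t=0$. Differentiating along the flow shows that $\mathcal L_Z$ has rate at most $\psi$ for this smooth metric.

Rescale the second summand of $E$ so that $|\mathbf n|\le\delta$, and apply Lemma 2.3 with $a/2$ in place of $a$. For small $a$, we obtain a metric on $\Lambda^kT^*X$ for which $\mathcal L_Y$ has rate at most $\Phi+3\delta$, with $\Phi$ as in (3.1).

*Step 2: a positive resolvent.* By (R3), $e^{t(Z+\psi)}:L^\infty\to L^1$ has exponential growth rate at most $h_{\rm top}+\delta$. So the resonances of $Z+\psi$ have real part at most $h_{\rm top}+\delta$. Put
$$x_+=-\tfrac12(h_{\rm top}+2\delta)^2,\qquad x_-=x_+-\tfrac12\|\psi\|_\infty^2-1,\qquad K=[x_-,x_+].$$
Then $\Pi=0$ for $P_\psi$. By Proposition 3.2, $K$ lies in the resolvent sets of $P_\psi$ and $P_\psi^*$, for $a$ small and then $\tau$ small.

We have $\frac12|p|^2-\Phi-x_->0$. By the maximum principle for Schwartz functions, $(P_\psi^*-x_-)^{-1}$ preserves positivity. Now use the series
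$$(P_\psi^*-x')^{-1}=\sum_{j\ge0}(x'-x)^j(P_\psi^*-x)^{-j-1},\qquad x'\ge x,$$
in finitely many small steps along $K$. It shows that $(P_\psi^*-x_+)^{-1}$ also preserves positivity.

*Step 3: a Kato inequality.* Let $u\in\mathcal S$ satisfy $Pu=zu$ with $\operatorname{Re}z\le x_+-4\delta$. We use the metric of Step 1. It is not parallel, and we compensate for this by working with $|u|^{1+\varepsilon}$ instead of $|u|$.

Let $\nabla'$ be the vertical part of a unitary connection which equals $\nabla$ outside a compact set, and let $\Delta'$ be its Laplacian. Then $|\Delta^Vu-\Delta'u|\le C(|\nabla'u|+|u|)$. For $t>0$ put
$$w_t=(|u|^2+t)^{(1+\varepsilon)/2},\qquad c_t=(1+\varepsilon)(|u|^2+t)^{(\varepsilon-1)/2}.$$
The chain rule and the rate bound give
$$\Delta^Vw_t\ge c_t\big(\operatorname{Re}(\Delta'u,u)+\varepsilon|\nabla'u|^2\big)\ge c_t\big(\operatorname{Re}(\Delta^Vu,u)-C\varepsilon^{-1}|u|^2\big),$$
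$$Yw_t\ge c_t\big(\operatorname{Re}(\mathcal L_Yu,u)-(\Phi+3\delta)|u|^2\big).$$
Use $Pu=zu$ and let $t\to0$. The function $w=|u|^{1+\varepsilon}$ satisfies, in the sense of tempered distributions,
$$\big(-\tfrac{\varepsilon^2}2\Delta^V-Y\big)w\le-(1+\varepsilon)\big(\tfrac12|p|^2-\Phi-3\delta-C\varepsilon-\operatorname{Re}z\big)w .$$
The last bracket is bounded below, uniformly in $z$ and $\tau$. Hence, for small $\tau$,
$$(P_\psi-x_+)w\le(\operatorname{Re}z-x_++3\delta+C'\varepsilon)w\le0 .$$

Pair this inequality with the non-negative Schwartz function $(P_\psi^*-x_+)^{-1}e^{-|p|^2}$. We get $\int we^{-|p|^2}\le0$, so $u=0$. Thus every eigenvalue satisfies $\operatorname{Re}z>x_+-4\delta$ for small $\tau$. Since $\delta$ is arbitrary, a) follows. ∎

### 5.3 Accurate estimates for the first ladder

*Proof of Theorem 1.2 d).* Since $V=0$, we may take $h=1$ and $\tau=\varepsilon$. Let $K$ be a compact neighbourhood of $[-h_{\rm top}^2/2,x_0]$ which meets no $\Sigma(\mu)$ with $n_{d-1}(\mu)>0$ other than $\Sigma(h_{\rm top})$. By (R2), $\Pi=e_1\ell_1$ has rank one and vanishes on the second summand of $E$.

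Write $N^V=N'+N''$, where $N'$ counts the vertical factors of a form on $M$ and $N''$ counts $dr$. The covariant radial derivative is $\partial_r-N'/r$. Therefore
$$\Delta^V=\partial_r^2+\frac{d-1-2N'}r\,\partial_r+\mathcal D^2,$$
and
$$P=P_0-\tfrac\varepsilon2+\varepsilon N''+\varepsilon\big(N'-\tfrac{d-1}2\big)(1+r^{-1}D_0)+\varepsilon^2\mathcal D^2.\tag{5.1}$$
Clearly $\ell_1N''=0$. We claim that
$$\ell_1(N'e_1)=\tfrac{d-1}2.\tag{5.2}$$

Let $\vartheta$ be the contact form on $M$, and let $\iota(q,p)=(q,-p)$. On $(d-1)$-forms in $\ker\mathbf i_Z$ consider the non-degenerate bilinear form
$$\mathfrak b(u,v)=\int_M\vartheta\wedge\iota^*u\wedge v.$$
Since $\iota$ reverses $Z$, the operator $\mathcal L_Z$ is its own transpose. The derivation $N'$ commutes with $\iota^*$ and equals $d-1$ on forms of top degree. So its transpose is $d-1-N'$. For large $\operatorname{Re}\lambda$, writing $R=R(\lambda)$, we obtain
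$$\mathfrak b(Ru,v)=\mathfrak b(u,Rv),\qquad\mathfrak b(RN'Ru,v)=\mathfrak b(u,R(d-1-N')Rv).$$
Both identities extend meromorphically. Their leading Laurent coefficients at $h_{\rm top}$ give $\ell_1(N'e_1)=d-1-\ell_1(N'e_1)$, which is (5.2).

Now apply $\pi_F\ell_1\chi$ to the first equation of (4.3), and use (5.1) and (4.6). The commutator $[P,\chi]$ contributes an exponentially small term, by (4.1). By (5.2) and (4.4),
$$\ell_1\big(N'-\tfrac{d-1}2\big)\chi u=\ell_1\big(N'-\tfrac{d-1}2\big)(1-\Pi)\chi u=O_{L^2}(\varepsilon^{1/2}\|f_+\|).$$
The operator $\pi_F(1+r^{-1}D_0)$ is uniformly bounded on functions supported in $\operatorname{supp}\chi$, because $D_0$ is bounded on $F$. We conclude that
$$E_{-+}(z)=z-\big(H|_F-\tfrac\varepsilon2\big)+O(\varepsilon^{3/2}).$$

The self-adjoint matrix $H|_F-\varepsilon/2$ has the simple eigenvalues $-h_{\rm top}^2/2+\varepsilon j$. For large $C$, the matrix $E_{-+}$ is invertible outside the discs of radius $C\varepsilon^{3/2}$ centred at these points. By the matrix Rouché theorem, each such disc inside $K$ contains exactly one eigenvalue of $P$, counted with multiplicity. It is real because $P$ has real coefficients. ∎

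### 5.4 Failure of the Hodge theorem

The first proof uses only Sections 2.1 and 2.2. We look for forms invariant under the orientation-preserving isometries of the hyperbolic plane. A similar ansatz is used for dynamos in [CL].

*Proof of Theorem 1.3 a).* In oriented orthonormal frames put
$$\theta=p_1f^2-p_2f^1,\qquad\hat\theta=p_1\hat f_2-p_2\hat f_1,\qquad t=|p|^2.$$
These are globally defined and are annihilated by $\nabla_{\mathcal Y}$. The quartic term of $\gamma$ vanishes on $1$-forms, and $\mathcal K=-t$ on $p^\perp$. So (2.1) gives
$$\gamma\theta=\gamma\hat\theta=-t(\theta-\hat\theta).$$

Let $L_j=L_j^{(1)}$ be the Laguerre polynomials, and define $\mathsf a$ by $\mathsf aL_j=(2j+1)L_j$. On forms $w(t)e^{-t/2}\theta$ and $w(t)e^{-t/2}\hat\theta$, the operator $\alpha$ acts on $w$ as $\mathsf a$ and $\mathsf a+1$ respectively. Set
$$u=e^{-t/2}\big[((\mathsf a+2)w)\,\theta-((\mathsf a+1)w)\,\hat\theta\big].$$
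Then
$$(b^2B+1)u=e^{-t/2}\big[(\mathsf a+1)(\mathsf a+2)w-b^2tw\big](\theta-\hat\theta).\tag{5.3}$$

Write $w=\sum_{j\ge0}\frac{(-1)^jy_j}{j+1}L_j$ and $x=b^2/2$. Recall that $tL_j=(j+1)(2L_j-L_{j+1}-L_{j-1})$. The right-hand side of (5.3) therefore vanishes if
$$y_{j-1}+y_{j+1}=\frac{2(j+\frac32-x)}x\,y_j\quad(j\ge0),\qquad y_{-1}=0 .$$
This is the Bessel recurrence, and it is solved by $y_j=J_{j+3/2-x}(x)$. The condition $y_{-1}=0$ is the equation in the theorem.

The sequence $y_j$ is non-zero and decays faster than any exponential. So the Hermite expansion of $u$ converges in $\mathcal S$, and $u\ne0$. Thus $-\varepsilon$ is an eigenvalue of $B^{(1)}$. By Lemma 2.1 there is a non-zero Schwartz $1$-form $u'$ with $Pu'=-\varepsilon u'$.

Let $\omega=\hat f_i\wedge f^i$ be the symplectic form. Exterior multiplication by $\omega$ is injective on $1$-forms. It commutes with $\Delta^V$, $|p|^2$ and $\mathcal L_Y$, and it raises $N^V$ by one. The tensor $\mathcal R$ vanishes on $1$-forms. It also vanishes on $3$-forms when $d=2$, since the result would have three horizontal factors. By (2.3),
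$$P(\omega\wedge u')=\omega\wedge(P+\varepsilon)u'=0 .$$
So $B^{(3)}$ has a non-trivial kernel, while $H^3(Q)=0$.

Finally, at $b^2=2j+1$ the function $J_{(1-b^2)/2}(b^2/2)$ equals $(-1)^jJ_j(j+\frac12)$. The first positive zero of $J_j$ exceeds $\sqrt{j(j+2)}$ [Wat, §15.3], and that of $J_0$ exceeds $2$. Hence $J_j(j+\frac12)>0$ for all $j\ge0$. The function therefore changes sign on each interval $2j+1<b^2<2j+3$. ∎

*Proof of Theorem 1.3 b).* Let $\lambda_0(b)$ be the eigenvalue of $B^{(d-1)}$ given by Theorem 1.2 d). By (R2) and Theorem 1.2 b), it is not an eigenvalue in degree $d-2$ for large $b$. It is non-zero, so the anticommutator structure of $B$ makes it an eigenvalue in degree $d$.

The function $b^2\lambda_0(b)=-h_{\rm top}^2b^2/2+O(b^{-1})$ is continuous. For each large integer $j$ it therefore takes the value $-j$ at some $b_j$ with $b_j^2=2j/h_{\rm top}^2+O(j^{-1/2})$.

On $T^*S^1$, the translation-invariant $2$-forms provide the eigenvalues $j/b^2$ for all $j\ge1$. By (2.1), the operator of $Q\times S^1$ is the sum of the operators of the two factors. At $b=b_j$ it thus has a non-trivial kernel in degree $d+2>\dim(Q\times S^1)$. ∎
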